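\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title[Free cylinders]{The classification of affine invariant submanifolds of rank at least three with a free cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A cylinder on a surface in an affine invariant submanifold $\cM$ is free if it can be twisted, with the rest of the surface held fixed, without leaving $\cM$. We prove that if $\cM$ has rank at least three and one surface in $\cM$ has one free cylinder, then $\cM$ is a component of a stratum or a full locus of covers of a component of a stratum. This is the classification predicted by Mirzakhani. Nothing is assumed about the genus, the zeros or the relative periods.

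As a consequence, a translation surface is generic, or covers a generic surface, as soon as it has a direction containing exactly one cylinder and five rationally independent absolute periods.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background.}
By the work of Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}, the $GL^+(2,\bR)$--orbit closures of translation surfaces are the affine invariant submanifolds. Their classification is open.

Wright \cite{W1} recorded two conjectures of Mirzakhani, according to which an orbit closure of rank at least two should be defined over $\bQ$ and should come from a stratum by a covering construction. Both fail in rank two \cite{MMW,EMMW}. Apisa and Wright asked whether Mirzakhani's classification is correct from rank three onwards \cite[Question 1.3]{AW3}. They proved that it is when the rank is at least $\frac g2+1$, where $g$ is the genus. In that range there is no room for covers of degree more than two.

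Here we consider orbit closures whose rank may be arbitrarily small compared with the genus. Covers of every degree then occur, and the main task is to construct the covering map.

\subsection{Statement of results.}
A translation or half-translation surface is called \emph{generic} if its orbit is dense in a component of its stratum. An affine invariant submanifold is \emph{trivial} if it is the orbit closure of a cover of a generic surface. The cover is allowed to be branched, and to have degree one. In rank at least two, the trivial submanifolds are the components of strata and the full loci of covers of components of strata of abelian or quadratic differentials (see Theorem \ref{T:marked}).

\begin{thm}\label{T:main}
Let $\cM$ be an affine invariant submanifold of rank at least three. If some surface in $\cM$ has a free cylinder, then $\cM$ is trivial.
\end{thm}

\head{Generic translation surfaces.}
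The hypotheses of Theorem \ref{T:main} can be verified on a single surface, with no prior knowledge of its orbit closure.

\begin{cor}\label{C:generic}
Suppose that the absolute periods of $(X,\omega)$ span a $\bQ$--vector space of dimension at least five, and that either
\begin{enumerate}
\item some direction contains exactly one cylinder, or
\item in some periodic direction, the modulus of one cylinder is not a rational linear combination of the moduli of the others.
\end{enumerate}
Then $(X,\omega)$ is generic or is a cover of a generic surface.
\end{cor}

The criterion of \cite{W1} requires the periods to avoid all linear relations over certain number fields. Corollary \ref{C:generic} tolerates a number of rational relations that grows with the genus.

\begin{eg}\label{E:minimal}
Let $(X,\omega)\in\cH(2g-2)$ consist of a single horizontal cylinder. Suppose that the lengths of its $2g-1$ horizontal saddle connections are distinct, and that four of them are independent over $\bQ$. Then $(X,\omega)$ is generic. In particular, the lengths can be taken in one fixed quartic field, whatever the genus.
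\end{eg}

\head{What remains open.}
We do not answer the question of Apisa and Wright in full, since we say nothing about orbit closures with no free cylinder. Theorem \ref{T:main} shows that on every surface in a counterexample, every cylinder must be $\cM$--parallel to another one. We also make no claim in rank two.

\subsection{Previous results}
Orbit closures of higher rank have been classified in hyperelliptic components by Apisa \cite{A1}, in full rank by Mirzakhani and Wright \cite{MW2}, and in high rank by Apisa and Wright \cite{AW3}. Each stratum contains only finitely many \cite{EFW}.

\head{Free cylinders.}
The results closest to Theorem \ref{T:main} recognize an orbit closure from its cylinders. Mirzakhani and Wright showed that $\cM$ is a component of a stratum if \emph{all} its cylinders are free \cite{MW2}. Apisa and Wright classified the $\cM$ in which every cylinder is free or has a twin \cite{AW2}. They also showed that a particular configuration of two nested cylinders forces $\cM$ to be a stratum component or a locus of holonomy double covers \cite[Section 7]{AW3}.

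\head{Generic translation surfaces.}
Criteria for genericity in terms of moduli of cylinders were found in genus three by Hubert, Lanneau and M\"oller \cite{HLM} and by Nguyen \cite{N}.

\subsection{Tools and motivation.}
A free cylinder can be stretched until it fills the surface. Near the resulting one-cylinder surface, $\cM$ is described by a polyhedral cone of lengths of horizontal saddle connections. Each of these saddle connections is crossed by a simple cylinder, and Wright's Cylinder Deformation Theorem turns this observation into a direct sum decomposition of the cone. We call this the Splitting Theorem.

Rotating a group of short saddle connections by $\pi$ gives another one-cylinder surface, whose cone must split as well. This rigidity forces the boundary of the cylinder to be periodic, and the periodicity is the covering map. The rank assumption supplies a spare group of saddle connections with which to test any three others.

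One-cylinder surfaces were used by Kontsevich and Zorich to classify components of strata \cite{KZ}. Our rotation is a relative of the overcollapsing of cylinders in the work of Apisa and Wright, and induction through the boundary is the strategy of \cite{MW1,MW2,AW3}.

\head{Organization.}
Section \ref{S:def} lists the results we quote, and Section \ref{S:gen} deduces Corollary \ref{C:generic} from Theorem \ref{T:main}. One-cylinder surfaces are introduced in Section \ref{S:one}, and the Splitting Theorem is proved in Section \ref{S:split}. Section \ref{S:words} contains the combinatorial argument, which proves Theorem \ref{T:main} when there is no rel. Sections \ref{S:overlap} and \ref{S:proof} treat the general case.

\section{Free cylinders and loci of covers}\label{S:def}

Surfaces are connected and may have marked points. We write $\Sigma$ for the set of zeros and marked points, and cylinders are maximal subject to avoiding $\Sigma$. A \emph{cover} $f:(X,\omega)\to(Y,q)$ is a branched cover with $f^*q=\omega^2$. The quadratic differential $q$ may be a square.

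Let $T\subset H^1(X,\Sigma;\bR)$ be the real tangent space of $\cM$, and let $V$ be its image in $H^1(X;\bR)$. (At a self-crossing of $\cM$ we always follow one branch.) The space $V$ is symplectic \cite{AEM}. Its dimension is $2r$, where $r$ is the \emph{rank}. We say that $\cM$ has \emph{no rel} if $\dim T=2r$.

A cylinder $C$ is \emph{free} if the class $\tau$ dual to its core curve lies in $T$. Equivalently, $C$ can be twisted and stretched within $\cM$. Two cylinders are \emph{$\cM$--parallel} if their core curves define proportional functionals on $T$.

\begin{thm}[Cylinder Deformation Theorem \cite{W2}]\label{T:CDT}
Shearing or stretching by the same amount all the cylinders in an equivalence class of $\cM$--parallel cylinders gives a path in $\cM$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{MW1}}]\label{T:bdy}
If surfaces in $\cM$ degenerate to a connected surface, then the limit lies in an affine invariant submanifold whose tangent space is the subspace of $T$ annihilating the vanishing cycles.
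\end{thm}

The next statement is the form in which we use the classification of marked points over strata.

\begin{thm}[{\cite{A2}, \cite[Theorems 1.3 and 1.4]{AW1}}]\label{T:marked}
Let $\cM$ be trivial of rank at least two, and let $X$ have dense orbit in $\cM$. There is a cover $f:X\to Y$, where $Y$ is not itself a cover of degree greater than one, with the following property. If $f(\Sigma)$ is marked on $Y$, then lifting deformations identifies a neighborhood of $Y$ in its stratum with a neighborhood of $X$ in $\cM$.
\end{thm}

Here $Y$ is obtained from a generic surface covered by $X$ by passing, in a hyperelliptic component, to the hyperelliptic quotient. The cited results say that any regular points marked on such a $Y$ move freely and independently.

\section{Generic translation surfaces}\label{S:gen}

\begin{proof}[\textbf{\emph{Proof of Corollary \ref{C:generic}}}]
Let $\cM$ be the orbit closure. The given cylinder is free. In case (1) this follows from Theorem \ref{T:CDT}. In case (2) the horocycle flow is a linear flow on the torus of twist parameters, and by Kronecker's theorem its closure contains all twists of that cylinder.

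Thus $V$ contains a nonzero integral class. The monodromy orbit of this class spans $V$, because $V$ is simple \cite[Theorem 5.1]{W1}. Hence $V$ is defined over $\bQ$, and the absolute periods of $\omega$ span a $\bQ$--vector space of dimension at most $2r$. So $r\geq3$, and Theorem \ref{T:main} applies.
\end{proof}

We now check Example \ref{E:minimal}. The period of a curve crossing the cylinder is a fifth independent period, so the corollary applies and $X$ does not cover a torus. A translation cover from $X$ to a surface of higher genus is totally ramified over the zero and unramified elsewhere. Since the lengths are distinct, it has degree one. The only other possible cover is the quotient by an involution negating $\omega$. Such an involution preserves each horizontal saddle connection, so it has $2g+2$ fixed points. In that case $X$ is generic in the hyperelliptic component.

\section{One-cylinder surfaces}\label{S:one}

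From now on $\cM$ has a free cylinder $C$, with core curve $\gamma$.

\subsection{Diagrams.}

\begin{lem}[Flattening]\label{L:flat}
Suppose that $X\in\cM$ has no vertical saddle connections and that $C\subset X$ is free. Then $X$ can be deformed within $\cM$, without changing real parts of periods or the vertical first return map to $\gamma$, to a surface on which $C$ is horizontal and dense.
\end{lem}

\begin{proof}
Make $C$ horizontal by a vertical shear. Multiply the height of $C$ by $1/\varepsilon$, and then contract the whole surface vertically by $\varepsilon$. The vertical flow is minimal, so the complement of $C$ is a finite union of rectangles running from the top of $C$ to the bottom. As $\varepsilon\to0$ their heights tend to zero and their widths are unchanged. No saddle connection shrinks to a point, since none is vertical. So the limit exists in the stratum, and it lies in $\cM$.
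\end{proof}

Since a generic rotation removes vertical saddle connections, $\cM$ contains surfaces consisting of one free horizontal cylinder. Fix one. Its horizontal saddle connections are called \emph{edges}, and form a set $E$. Each edge appears once on the top of $C$ and once on the bottom. We call these its two \emph{sides}, and write $\iota$ for the involution exchanging them.

Orient the top from left to right and the bottom from right to left. The words \emph{before} and \emph{after} refer to these orientations, and the gluing of a side $x$ to $\iota x$ reverses them. A \emph{corner} is the place where two consecutive sides meet. Let $R$ be the permutation taking the corner before $x$ to the corner after $\iota x$. The orbits of $R$ list the corners around the points of $\Sigma$. For $J\subset E$, a \emph{$J$--run} is a maximal string of consecutive sides of edges in $J$.

Evaluation on edges maps $T$ onto a subspace $U\subset\bR^E$, with kernel $\bR\tau$. Set
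\[U^+=U\cap\bR_{\geq0}^E,\qquad \ell(u)=\sum_{e\in E}u_e.\]
The gluing pattern together with $U$ is a \emph{diagram} of $\cM$. Every positive $\lambda\in U$ is the vector of edge lengths of a surface in $\cM$ of circumference $\ell(\lambda)$, with arbitrary twist and height. For almost every $\lambda$ and twist this surface has dense orbit in $\cM$, because there are only countably many affine invariant submanifolds \cite{EMM,W1}.

By a \emph{ray} we mean a nonzero vector on an extreme ray of $U^+$, considered up to scale. Given a nonzero face of $U^+$, contract the edges that vanish on it. By Theorem \ref{T:bdy}, the result is a diagram of another affine invariant submanifold, whose cone is that face. We call this diagram a face too.

\subsection{Labels.}
Let $\delta_e$ be a closed curve that crosses the edge $e$ once upward and meets no other edge. Its homology class is defined modulo $\gamma$. The \emph{label} of $e$ is the image
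\[t(e)\in T^*/\bR\ell\]
of $\delta_e$. With the appropriate sign for $\tau$, every label takes the value $1$ on $\tau$.

The $\delta_e$ and $\gamma$ generate $H_1(X)$, so the labels span $V^*/\bR\ell$, which has dimension $2r-1$. A vector $u\in U$ is Poincar\'e dual to $\sum u_e\delta_e$ modulo $\gamma$. So the isomorphism $V/\bR\tau\to V^*/\bR\ell$ given by the symplectic form sends the class of $u$ to $\sum u_et(e)$.

\subsection{Rotation.}

\begin{lem}\label{L:rot}
Let $J$ be the set of edges vanishing on a nonzero proper face of $U^+$. Move each $J$--run from its place just before a side $x$ to the place just after $\iota x$. The result is a diagram of $\cM$, and the following hold.
\begin{enumerate}
\item Let $w_u(x)$ be the $u$--length of the $J$--run just before $x$, or zero if there is none. The new space of lengths is the image of $U$ under $u\mapsto u'$, where $u'_e=-u_e$ for $e\in J$, and
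\[u'_e=u_e+w_u(x)+w_u(\iota x)\]
for an edge $e\notin J$ with sides $x,\iota x$.
\item Edges outside $J$ keep their labels. If $e\in J$, and the runs containing its two sides were followed by sides of $f$ and $f'$, then the new label of $e$ is $t(f)+t(f')-t(e)$.
\end{enumerate}
\end{lem}

We call this operation \emph{rotating $J$}. There is also a \emph{backward} rotation, in which the roles of before and after are exchanged.

\begin{proof}
Take $\lambda$ generic in the face, $u\in U^+$ generic, and a generic twist. Give each edge $e$ the holonomy $\lambda_e+\varepsilon e^{i\theta}u_e$. For small $\varepsilon$ and $0\leq\theta\leq3\pi/4$ the top and the bottom remain disjoint embedded broken lines, so this defines a path in $\cM$.

At $\theta=3\pi/4$ each $J$--run doubles back. Together with the next side $x$ it bounds a wedge of the surface, and it hides an initial segment of $x$ from the vertical rays leaving $\gamma$. This segment is glued to a final segment of $\iota x$. A vertical ray that reaches that final segment emerges in the wedge, and next crosses the run. So flattening gives the stated diagram, with the stated lengths.

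For $e\notin J$ the curve $\delta_e$ is unchanged. For $e\in J$ the new curve passes through two wedges. It crosses the old edges $f$ and $f'$ positively, and it crosses the old edge $e$ negatively, since $e$ now points to the left. Negative values of $\theta$ give the backward rotation.
\end{proof}

\subsection{Models.}
A \emph{model} of a diagram is an orientation preserving local isometry from $\partial C$ onto a union of one or two circles, defined for all positive $\lambda\in U$ with constant combinatorics, with two properties. First, the gluing descends to the target. Thus the target is divided into intervals, each of which is glued to another or folded onto itself, and we call the results \emph{model edges}. Second, the lengths of the model edges are linearly independent functionals on $U$.

\begin{lem}\label{L:model}
If some diagram of $\cM$ has a model, then $\cM$ is trivial.
\end{lem}

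\begin{proof}
If the target has two circles, they are glued to each other and so have equal length. In either case the fibers of the map are therefore the orbits of a finite group acting on $C$. The group consists of horizontal translations, together with half-turns if the target is one circle. Gluing up the quotient of $C$ gives a surface $Y$ covered by $X$.

The lengths of the model edges and the twist are the real parts of a system of period coordinates for the stratum of $Y$, with all vertices marked. They vary independently, so $Y$ is generic for almost every $\lambda$ and twist.
\end{proof}

\section{The Splitting Theorem}\label{S:split}

\begin{thm}[The Splitting Theorem]\label{T:split}
All edges in the support of a ray have the same label. Consequently $U=\bigoplus_tU_t$, where $U_t$ consists of the vectors in $U$ supported on edges with label $t$.
\end{thm}

\begin{proof}
Let $e$ be an edge and let $\lambda\in U$ be positive. Twist $C$ until the top side of $e$ lies directly above the bottom side. The strip between them is a vertical cylinder with core curve $\delta_e$. Let $v_f$ be the length of the part of the edge $f$ covered by this cylinder and those $\cM$--parallel to it. By Theorem \ref{T:CDT},
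\[v\in U,\qquad 0\leq v\leq\lambda,\qquad v_e=\lambda_e.\]
If one of these cylinders crosses each edge $f$ exactly $n_f$ times, then $\sum n_ft(f)$ is a multiple of $t(e)$. Evaluating on $\tau$ shows that the multiple is $\sum n_f$. Summing over the cylinders, weighted by their widths, we get
\begin{equation}\label{E:avg}
\sum_fv_f\,t(f)=\ell(v)\,t(e).
\end{equation}

Now let $u$ be a ray with $u_e>0$, and let $\lambda$ tend to $u$. A limit $v$ of the corresponding vectors satisfies $0\leq v\leq u$ and $v_e=u_e$. Since $u$ is extreme, $v=u$. So \eqref{E:avg} holds for $u$, and it gives a formula for $t(e)$ that does not depend on $e$.
\end{proof}

We record three consequences.

\begin{cor}\label{C:split}\
\begin{enumerate}
\item Two edges whose lengths are proportional functionals on $U$ have the same label.
\item If the labels of the edges surviving in a face span $V^*/\bR\ell$, then the face has rank $r$, and its labels satisfy the same linear relations as before.
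\item If $\cM$ has no rel, then there are exactly $2r-1$ rays, and their labels are linearly independent.
\end{enumerate}
\end{cor}

\begin{proof}
In (1), the two edges lie in the support of a common ray. In (2), a ray $u$ with label $t$ has $\sum u_et(e)=\ell(u)t$, so the tangent space of the face surjects onto $V$. In (3), there are at least $2r-1=\dim U$ labels, so each $U_t$ is a line.
\end{proof}

\section{Words}\label{S:words}

Call $\cM$ \emph{split} if in each of its diagrams the supports of distinct rays are disjoint. By Corollary \ref{C:split}(3), this holds when $\cM$ has no rel. In this section we assume that $\cM$ is split and that $r\geq3$.

\subsection{The uniformity condition.}
A \emph{word} is a diagram of $\cM$ or a face of one. Its \emph{letters} are the supports of its rays. They partition the edges, and each letter appears on both boundary circles. We fix a ray $\lambda^i$ for each letter $i$, and use it to measure the edges of $i$. Deleting letters from a word gives a word. A diagram of $\cM$ has at least $2r-1\geq5$ letters.

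\begin{lem}\label{L:uniform}
Rotating a letter $j$ in a word with at least two letters gives a word with the same letters. Moreover, if $w_j(x)$ is the length of the $j$--run just before $x$, then for each letter $i\neq j$ the ratio
\begin{equation}\label{E:uniform}
\frac{w_j(x)+w_j(\iota x)}{\lambda^i_e}
\end{equation}
is the same for all edges $e=\{x,\iota x\}$ of $i$. The same holds with ``after'' in place of ``before''.
\end{lem}

\begin{proof}
Suppose the word is obtained from a diagram of $\cM$ by deleting a set of edges $K$. Let $\lambda\in U^+$ have as its support the letters of the word other than $j$, and let $\mu\in U^+$ have support $K$. Take these vectors and the twist to be generic. For small $\varepsilon$ and $\eta>0$, the surface $X_\eta$ with edge holonomies
\[\lambda+\varepsilon e^{3\pi i/4}\lambda^j+\eta\mu\]
lies in $\cM$. Its limit $X_0$ is the surface whose flattening is the rotated word.

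As $\eta\to0$, each component of $K$ shrinks to a point of $X_0$, and a neighborhood of it contains only horizontal saddle connections. Between successive visits to $\gamma$, a vertical trajectory comes close to at most one such point, since $X_0$ has no vertical saddle connections. So the flattening of $X_\eta$ has one long edge for each edge of the flattening of $X_0$, and its other edges are homologous to combinations of edges of $K$. Contracting these short edges induces the same map on relative homology as contracting $K$. Hence a vector in $T$ vanishes on the short edges if and only if it vanishes on $K$. This exhibits the rotated word as a face of a diagram of $\cM$.

In particular its rays have disjoint supports. By Lemma \ref{L:rot}(1), the vectors in its space of lengths that vanish on $j$ are spanned by the $\lambda^i$ with $i\neq j$. So these are rays, and the remaining ray has support $j$. The image of $\lambda^j$ under $u\mapsto u'$ is a combination of rays, and this says that \eqref{E:uniform} is constant.
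\end{proof}

A corner is of \emph{kind} $(j|i)$ if it comes after a side of $j$ and before a side of $i$. If there is such a corner and $j\neq i$, we call $j$ a \emph{predecessor} of $i$, and $i$ a \emph{successor} of $j$. By Lemma \ref{L:uniform}:
\begin{quote}
(U)\quad If $j$ is a predecessor of $i$, then every edge of $i$ has a side preceded by $j$. Likewise for successors.
\end{quote}
So $i$ has at most two predecessors. If it has two, then each edge of $i$ has one side preceded by each of them, and there are no corners $(i|i)$. The same goes for successors.

A \emph{fork} is a letter with two predecessors or two successors. If all letters have one predecessor, or all have one successor, then the runs on both circles follow a single cyclic order of the letters. In that case neither the word nor any of its faces has a fork.

Write $\Delta-a$ for the word $\Delta$ with the letter $a$ deleted. The runs of $a$ \emph{occupy} a set $W$ of corners of $\Delta-a$. Rotating $a$ replaces $W$ by $R(W)$, where $R$ is computed in $\Delta-a$. We write $W_s=R^s(W)$.

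\subsection{Mixed letters.}
A letter with two predecessors and two successors has its sides divided into halves in two ways. Call the letter \emph{mixed} if the two partitions differ.

Two letters $a,a'$ of a diagram form a \emph{bound pair} if they have the same label and, after rescaling $\lambda^{a'}$, their sides can be matched so that each side of $a$ is next to a side of $a'$ of the same length.

\begin{lem}\label{L:mixed}
If some word has a mixed letter, then some diagram of $\cM$ has a bound pair.
\end{lem}

\begin{proof}
Let $i$ be mixed, with predecessors $a,a'$. Let $A$ and $A'=\iota A$ be the sets of sides of $i$ that they precede. Both successors of $i$ occur after $A$, and both occur after $A'$.

Choose a successor $b\neq a$, and rotate $a$. The sides of $i$ now followed by $a$ are exactly those in $A'$. Some side in $A$ is still followed by $b$, so by (U) all of them are. Hence in the original word the other successor of $i$ is $a$, and the string $aia$ is always followed by $b$. (A letter in a string stands for a run.) By symmetry $a'$ is a successor as well, so $b=a'$. We have shown:
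\begin{equation}\label{E:strings}
\text{if $i$ is mixed, the strings $a\,i\,a\,a'$ and $a'i\,a'a$ both occur.}
\end{equation}

Delete all letters but $i,a,a'$, obtaining a word $\Delta$. In it $i$ is still mixed and all six kinds of corners between distinct letters occur. By (U), all runs are single sides and the six kinds are equally numerous.

The word $\Delta$ is a face of a diagram $\Omega$ of $\cM$. Restore one further letter $m$ of $\Omega$, and consider the sets $W_s$ of corners of $\Delta$ that it occupies. Each $W_s$ is a union of kinds. Indeed, suppose it contained only part of the kind $(y|x)$, and let $z$ be the third letter. Since $x$ has at most two predecessors, $W_s$ would contain all of $(z|x)$. Some edge of $x$ would then have no side preceded by $y$, contrary to (U).

If no $W_s$ contained a corner next to $i$, then $i$ would remain mixed with $m$ present, while $m$ would fill $(a|a')$ or $(a'|a)$. This contradicts \eqref{E:strings}. So some $W_s$ contains $(a|i)$ or $(a'|i)$. As $i$ is mixed, $W_{s+1}$ meets, and hence contains, both $(i|a)$ and $(i|a')$.

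In this position the successors of $m$ are $a$ and $a'$, and they follow equally many sides of $m$. So $W_{s+1}$ contains no corner before $i$, and it contains both or neither of $(a'|a)$ and $(a|a')$. It cannot contain both, or $m$ would have three predecessors. Thus $W_{s+1}=(i|a)\cup(i|a')$.

The part of $W_{s+2}$ lying after $a$ consists of the corners after those sides of $a$ that are preceded by $a'$. By counting, it is a single kind. Applying $\iota$ to the middle side of a string $iaa'$ gives the middle side of a string $a'ai$, so this kind is $(a|i)$. The same applies to $a'$. Therefore each side of $a$ is next to exactly one side of $a'$ and conversely, and the sets $W_s$ alternate between the corners before $i$ and the corners after $i$.

Since $m$ was arbitrary, the corners $(a|a')$ and $(a'|a)$ of $\Delta$ are corners of $\Omega$, and they form an $R$--invariant set. A small loop around one of the corresponding points of $\Sigma$ crosses edges of $a$ and of $a'$ alternately, with opposite signs. It is null-homologous in $X$, so $a$ and $a'$ have the same label.

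Finally, scale so that $\ell(\lambda^a)=\ell(\lambda^{a'})$. The corners $(a|a')$ match the edges of $a$ bijectively with those of $a'$. By \eqref{E:uniform}, matched edges have a constant ratio of lengths, which must be $1$. The same holds for $(a'|a)$.
\end{proof}

\emph{For the rest of this section we assume that no word has a mixed letter.}

\subsection{Three letters.}
Call a word \emph{standard} if its runs can be divided into \emph{types} so that
\begin{itemize}
\item the runs of a type belong to one letter, and the runs that follow them form a type;
\item each letter has either one type, or two types that consist of single sides and are exchanged by $\iota$.
\end{itemize}
A word without a fork is standard.

\begin{lem}\label{L:three}
Every word with three letters is standard. If it contains a string $kxk$, then it has no corner $(k|k)$, and after deleting $x$ every run of $k$ has two sides, with $\iota$ exchanging first sides and second sides.
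\end{lem}

\begin{proof}
We may assume there is a fork, since otherwise $kxk$ does not occur. The directed graph of the successor relation is then strongly connected with at least four arcs. It cannot have exactly five. For if only $i\to k$ were missing, then the kinds $(j|k)$, $(k|j)$ and $(k|i)$ would be equally numerous by (U), and $k$ would be left twice as often as it is entered. Three cases remain.

(a) The arcs are $j\leftrightarrow i\leftrightarrow k$. As $i$ is not mixed, its sides occur either in the strings $jij$ and $kik$, or in $jik$ and $kij$. In the first case a circle would miss a letter. So each circle is a repetition of $jiki$.

(b) The arcs are $i\leftrightarrow j\to k\to i$. Each circle is made of strings $k(ij)^n$ with varying $n\geq1$. The sides of $i$ that are initial in such a string are exchanged by $\iota$ with those that are not, so the average value of $n$ is $2$. Rotate $j$. Now the initial sides of $i$ are followed by $j$, and the others are followed by $i$ or $k$, at least one of them by $k$. So $i$ has two successors, and there is no corner $(i|i)$. Thus $n\leq2$ always, and hence $n=2$ always. Each circle is a repetition of $kijij$.

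(c) All six arcs occur. Divide the sides of each letter according to their predecessors. Since no letter is mixed, this is a division into types.

In each case the word is standard, because $\iota$ exchanges the two halves of a fork. The second assertion is visible in (a) and (b). In (c), let $y$ be the third letter. Since $x$ is not mixed, its sides occur only in $kxk$ and $yxy$. If the sides of $k$ occurred in $xkx$ and $yky$, a circle would miss $y$. So they all occur in strings $ykxky$, and the assertion follows.
\end{proof}

\begin{lem}\label{L:ends}
In a word with at least three letters, $\iota$ takes first sides of runs to last sides of runs. Every run has at most two sides.
\end{lem}

\begin{proof}
Consider a letter $k$ that has a corner $(k|k)$. It has a single predecessor $x$. Deleting all letters except $k$, $x$ and one other does not change the runs of $k$. By Lemma \ref{L:three} the string $kxk$ does not occur, so deleting $x$ does not change them either.

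If $\iota$ took a first side to a side that is not last, then rotating $x$ would create a string $kxk$. Lemma \ref{L:three}, applied to the rotated word, would then give a contradiction. So $\iota$ is a bijection from first sides to last sides. By (U) each edge has a side that is first, so every side is first or last.
\end{proof}

\subsection{Adding a letter.}

\begin{prop}\label{P:standard}
Every word with at least three letters is standard.
\end{prop}

\begin{proof}
A word with a fork has a three-letter face with a fork, and the words in between have forks too. So it suffices to show that $\Delta$ is standard when $\Delta'=\Delta-a$ is standard and has a fork.

Suppose that $\Delta$ contains a string $iai$. Then $i$ has a corner $(i|i)$ in $\Delta'$, so it has one type and one predecessor $j$ there. Apply Lemma \ref{L:three} to the face with letters $i,a,j$. We find that all runs of $i$ in $\Delta'$ have two sides, and that $a$ occupies all the corners $(i|i)$. These corners form an $R$--invariant set, so the same is true after rotating $a$. For each such letter $i$, cut its runs in two and regard the first and the second sides as two types.

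For a type $P$ of $\Delta'$, let $SP$ be the following type. Let $\overline P$ be the other type of the same letter, or $P$ itself if there is no other. A nonempty set of types that is closed under $S$ and $P\mapsto\overline P$ contains all types. In particular all types have the same size. Let $c(P)$ be the set of corners just before the runs of type $P$. By Lemma \ref{L:ends},
\[R\,c(P)=c(S\overline P).\]

\emph{Step 1: each $W_s$ is a union of sets $c(P)$.} Call $P$ \emph{broken} if some $W_s$ contains part but not all of $c(P)$. Then $S\overline P$ is broken too. Let $i$ be the letter of $P$, and $j$ the letter of $S^{-1}P$. We have $j\neq i$, since the corners at which we have cut are always occupied.

In the corresponding rotation of $\Delta$, the letter $i$ has predecessors $a$ and $j$. So each edge of $i$ has one side preceded by each. It follows that $\overline P$ is broken, and that $j$ is the only predecessor of $i$ in $\Delta'$. Thus if one type is broken then all are, and $\Delta'$ has no fork. This is a contradiction.

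\emph{Step 2: for types $P\neq Q$, there is an $s$ such that $R^sc(P)$ and $R^sc(Q)$ lie before different letters.} Otherwise these sets are $c(P_s)$ and $c(\overline{P_s})$ for some types $P_s$, and
\[\{P_{s+1},\overline{P_{s+1}}\}=\{SP_s,S\overline{P_s}\}.\]
So every type occurs among the $P_s$ and $\overline{P_s}$, and the two types of each letter are followed by the same letter. Again $\Delta'$ would have no fork.

\emph{Step 3.} Let $W$ be the union of $q$ of the sets $c(P)$. If $q=1$, the runs of $a$ form one type and $\Delta$ is standard. If $q\geq2$, then by Step 2 some rotation gives $a$ two successors. So the runs of $a$ are single sides, and $\iota$ exchanges those followed by one successor with those followed by the other. A letter has at most two types, so $q$ is $2$ or $4$. If $q=2$, then $\Delta$ is standard.

If $q=4$, then in every rotation $a$ has two successors, and they divide the four sets into two pairs. The division by predecessors at step $s+1$ is the division by successors at step $s$. As $a$ is not mixed, the division is the same for all $s$. This contradicts Step 2.
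\end{proof}

\begin{lem}\label{L:lengths}
In a standard word with at least three letters, all runs of a letter have the same length, and the word has a model.
\end{lem}

\begin{proof}
Scale each letter so that its runs have average length $1$. The runs of each type then have average length $1$. For a run $\sigma$, let $p\sigma$ be the preceding run. Let $\sigma^*$ be the run that begins with $\iota x$, where $x$ is the last side of $\sigma$. Both $p$ and $*$ are permutations taking types to types. We claim that
\begin{equation}\label{E:mean}
2|\sigma|=|p\sigma|+|p\sigma^*|.
\end{equation}

Suppose that the letter of $\sigma$ has one predecessor, and let $\mu$ be the constant \eqref{E:uniform}. If $\sigma$ is a single side, then $\mu|\sigma|=|p\sigma|+|p\sigma^*|$. If it has two sides, their lengths are $|p\sigma|/\mu$ and $|p\sigma^*|/\mu$, and the same equation holds. Averaging gives $\mu=2$. If the letter has two predecessors, then $|\sigma|/|p\sigma|$ is constant on each type by \eqref{E:uniform}, hence equal to $1$, and $|\sigma|=|\sigma^*|$. This proves \eqref{E:mean}.

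The set of runs of maximal length is therefore invariant under $p$ and $*$. Since $p$ is transitive on each circle and $*$ exchanges the circles, all runs have length $1$. The computation above then shows that a run with two sides is divided at its midpoint.

Now identify all runs of the same type. A letter with two types descends to two intervals glued together, and a letter with one type descends to a folded interval. The lengths of different letters are independent, so this is a model.
\end{proof}

Dropping the assumption on mixed letters, we have proved the following.

\begin{cor}\label{C:words}
Let $\cM$ be split of rank at least three. Either some diagram of $\cM$ has a bound pair, or all diagrams are standard and $\cM$ is trivial. The second alternative holds if $\cM$ has no rel.
\end{cor}

The last sentence holds because distinct letters then have distinct labels.

\section{Overlapping rays}\label{S:overlap}

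Bound pairs, and rays whose supports overlap, do occur in loci of covers. They arise when a branch point moves along an edge of the base and only some of its preimages are ramified. We must show that they have no other source.

A \emph{block} of a diagram is a maximal string of consecutive sides with the same label.

\begin{prop}\label{P:overlap}
Suppose that $r\geq3$ and that a diagram has two distinct rays whose supports meet. Then it has two such rays $u,u'$ that give the same length to every block.
\end{prop}

\begin{proof}
We can choose overlapping rays $u,u'$ that span a two-dimensional face. Indeed, a ray $u$ and the rays adjacent to it span $U$. If none of the latter overlaps $u$, then every vector restricts to a multiple of $u$ on the support of $u$, and so no other ray overlaps $u$.

Scale so that $\ell(u)=\ell(u')$. Let $e$ be an edge in both supports, and let $t$ be its label. Choose rays $v_1,\dots,v_{2r-2}$ whose labels complete $t$ to a basis. Consider the faces
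\[N=\langle u,v_1,\dots\rangle,\qquad N'=\langle u',v_1,\dots\rangle,\qquad F=\langle u,u',v_1,\dots\rangle.\]
They have rank $r$ by Corollary \ref{C:split}(2). So $N$ and $N'$ have no rel, and they are standard.

Let $W$ and $W'$ be the sets of corners of the face $\langle v_1,\dots,v_{2r-2}\rangle$ occupied by $u$ and by $u'$. We will show that $W=W'$.

Each type of runs of $u$ in $N$ contains a side of $e$, and likewise for $u'$ in $N'$. So $u$ and $u'$ have the same predecessors, and for each predecessor $k$ some corner after $k$ lies in $W\cap W'$. Also, $kuk$ occurs in $N$ if and only if $ku'k$ occurs in $N'$. When these strings occur, $k$ has two types and its runs are single sides. In every case, then, the runs of $k$ are the same in $N$, $N'$ and $F$.

\emph{Step 1: $W\cap W'$ contains more than half of $W'$, and more than half of $W$.} Let $J'$ be the set of edges in the support of $u'$ but not of $u$, and define $J$ symmetrically. Both are nonempty, since $u$ and $u'$ are extreme.

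We first show that some side of $J'$ lies in a corner belonging to $W$. Suppose not, and fix a predecessor $k$. For an edge $f$ with label $t$, let $o_f$ be the total length of the $k$--runs just before the two sides of $f$. Computing this in $N$, $N'$ and $F$ gives vectors $o^N,o^{N'},o^F$. By \eqref{E:uniform}, $o^N$ and $o^{N'}$ are positive multiples of $u$ and $u'$.

When $k$ is rotated in $F$, the new labels of its edges involve the old label of $k$ with coefficient $-1$, so they differ from $t$. The Splitting Theorem and Lemma \ref{L:rot}(1) then show that $o^F$ lies in the span of $u$ and $u'$. By our supposition, $o^F$ agrees with $o^N$ on the support of $u$ and with $o^{N'}$ on $J'$. So $o^F-o^N$ is a nonzero combination of $u$ and $u'$ that vanishes on $J$ and on $e$. This is impossible.

Hence in $F$ some $J'$--run is next to a side in the support of $u$. Say it is followed by that side; in the other case use a backward rotation. The edges of $J'$ have proportional lengths on $F$, so after rotating $J'$ they have equal labels. By Lemma \ref{L:rot}(2) and the independence of the labels, \emph{every} edge of $J'$ has a side whose run is followed by a side with label $t$. That side lies in a corner of $W$.

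The other edges in the support of $u'$, which include $e$, have both sides in corners of $W$. So more than half of the total $u'$--length of the boundary lies in $W\cap W'$. All runs of $u'$ have equal length by Lemma \ref{L:lengths}, and this proves the claim for $W'$. The claim for $W$ is symmetric.

\emph{Step 2: $W=W'$.} Rotate a predecessor $k$ in any one of $N$, $N'$ and $F$. The new labels of its edges agree. So the number of sides of an edge of $k$ whose runs are followed by the label $t$ does not depend on the edge. The runs of $k$ have equal length. It follows that each of $W$, $W'$ and $W\cup W'$ comes after exactly half, or all, of the runs of $k$.

The parts of $W$ and $W'$ lying after $k$ intersect, so either they are equal or one is half of the other. If there are two predecessors, each accounts for half of $W$ and half of $W'$, so the same alternative holds for both. Thus either $W=W'$ or one is half of the other. Step 1 excludes the second possibility.

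\emph{Step 3.} By Lemma \ref{L:lengths}, $u-u'$ gives length zero to every block of $F$. In the original diagram, then, $u-u'$ gives length zero to any arc of $\partial C$ between two sides whose labels are linearly independent together with $t$.

Consider a block with label $t$, and let $t_1,t_2$ be the labels of the sides on its two ends. The labels span a space of dimension $2r-1>3$, so there is a side on the same circle whose label is outside the span of $t,t_1,t_2$. Measuring from that side to the two ends of the block shows that $u-u'$ gives the block length zero.
\end{proof}

\section{Construction of the cover}\label{S:proof}

Let $r\geq3$, and fix a diagram. The length of a block is a linear functional on $U$. Starting from a block and going around its circle forever, we read a periodic sequence of labels and length functionals. Call two blocks \emph{equivalent} if they give the same sequence. Identifying equivalent blocks defines a local isometry
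\[\pi:\partial C\to\Gamma\]
onto one or two circles. For an edge $e$, let $\kappa(e)$ be the unordered pair of equivalence classes of the blocks containing its sides. We also regard $\kappa$ as a step function on $\partial C$.

\begin{lem}\label{L:kappa}
The gluings along two edges with the same value of $\kappa$ project to restrictions of a single isometry between the corresponding blocks of $\Gamma$.
\end{lem}

\begin{proof}
In coordinates measured from the beginnings of the two blocks, the gluing along $e$ is $s\mapsto c_e-s$. Here $c_e$ is a combination of lengths of edges with label $t(e)$.

Suppose $\kappa(e)=\kappa(e')$. Equivalent blocks on one circle differ by a rotation through a rational multiple of $\ell$. If $\Gamma$ is a single circle, the same holds for equivalent blocks on different circles, once the origins are placed at equivalent blocks. So $c_e-c_{e'}$ agrees with $\delta_{e'}-\delta_e$ modulo $\bR\ell$. As the labels are equal, it is a multiple of $\ell$. It vanishes on a ray with a different label, so it is zero.
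\end{proof}

\begin{lem}\label{L:trivial}
If $\cM$ is trivial, then $\pi$ is a model whose edges correspond bijectively to the values of $\kappa$. Moreover $\kappa$ is constant on the support of each ray.
\end{lem}

\begin{proof}
Choose lengths and twist so that the surface $X$ has dense orbit, and let $f:X\to Y$ be as in Theorem \ref{T:marked}. Twists in different horizontal cylinders of $Y$ would lift to independent vectors of $T$ vanishing on all edges. So $Y$ has one horizontal cylinder. Either $C$ covers it, or $C$ is folded in half by $f$ and its middle leaf maps to a segment joining two poles. In both cases $f$ induces a local isometry from $\partial C$ to a union $\Gamma'$ of one or two circles, compatible with the gluing.

Divide $\Gamma'$ at the zeros of $Y$ only, so that a pole is the midpoint of a folded interval. All preimages of these zeros lie in $\Sigma$, so each edge of $X$ lies over a single edge of this division. The lengths of the horizontal saddle connections of the marked surface $Y$ that lie in $\Gamma'$ are coordinates on $U$. Hence $U$ is a direct sum of subspaces, one supported over each edge of the division. In particular each ray lies over one such edge.

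The equalities of lengths that define the map to $\Gamma'$ are linear, so they hold on all of $U$. Thus $\Gamma'$ is a model. Edges over the same model edge have the same label, since their gluings differ by rational multiples of $\ell$. So blocks descend to $\Gamma'$, and $\pi$ factors through $\Gamma'$.

Suppose that two distinct blocks of $\Gamma'$ are equivalent. They have the same length functional, so every model edge with a side in one has its other side in the other. Moving along the circles, we see that all blocks of $\Gamma'$ are paired in this way. By Lemma \ref{L:kappa} the gluing descends to $\Gamma$, with every block folded. Then $Y$ is a double cover, contrary to its choice. Hence $\Gamma'=\Gamma$.

Finally, suppose that two model edges have the same value of $\kappa$. They are glued by the same isometry. Take the interval between their sides in one block, using sides on the same side of the fixed point if the block is glued to itself. This interval and its image are disjoint and have the same length functional. So every model edge with a side in it has its other side in the image, and is glued by the same isometry. The division points in the closed interval are then regular points of $Y$, which is a contradiction.
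\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem \ref{T:main}}}]
We use induction on the dimension of $\cM$, with the rank $r\geq3$ fixed. By Corollary \ref{C:words} and Proposition \ref{P:overlap}, we may assume that some diagram has distinct rays $u,u'$ with the same label such that
\begin{itemize}
\item the vector $\rho=u-u'$ gives length zero to every block, and
\item the supports of $u$ and $u'$ overlap or form a bound pair.
\end{itemize}
We will show that $\pi$ is a model of this diagram.

Call a facet of $U^+$ \emph{transverse} if its span does not contain $\rho$. The span of such a facet is isomorphic to $U/\bR\rho$, and the lengths of the blocks are functionals on this quotient. So no block disappears in the facet. By Corollary \ref{C:split}(2), the facet has rank $r$, and it has the same labels, the same equivalence of blocks and the same $\kappa$ as the whole diagram. It is trivial by induction, so Lemma \ref{L:trivial} applies to it.

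A ray is cut out by the facets that contain it, so it lies in a transverse one. Hence $\kappa$ is constant on the support of every ray, and $U^+$ is a direct sum of cones indexed by the values of $\kappa$. The value of $\kappa$ on a ray is determined by the blocks to which the ray gives positive length. So $u$ and $u'$ have the same value. Let $K$ be the set of all edges with this value.

We claim that $\rho$ gives length zero to each $K$--run. Choose $\lambda\in U^+$ with support $E\setminus K$. Define the \emph{address} of a $K$--run to be the equivalence class of its block, together with its $\lambda$--distance from the beginning of that block. Different $K$--runs in one block have different addresses.

The vector $\lambda+u$ lies in a transverse facet. By Lemma \ref{L:trivial}, the $K$--runs of positive $u$--length form the full preimage of one model edge. So they have equal lengths, and they are precisely the $K$--runs with certain addresses, one or two in number. These are the addresses of the runs containing the two sides of any edge in the support of $u$. The same is true for $u'$.

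If the supports overlap, a common edge shows that $u$ and $u'$ have the same addresses. For a bound pair the same is true, because each side of either letter lies in a $K$--run with a side of the other. Since $\ell(u)=\ell(u')$, the claim follows.

Consequently the step function $\kappa$ on $\partial C$ depends only on the vector of lengths modulo $\rho$. Every positive vector can be moved in the direction of $\rho$ until it meets a transverse facet. So for all positive vectors $\kappa$ descends to $\Gamma$, and each of its values is taken on one or two intervals, as in Lemma \ref{L:trivial}. By Lemma \ref{L:kappa} the gluing descends as well.

The resulting edges correspond to the values of $\kappa$. Their lengths are independent, because $U^+$ is a direct sum over these values. Thus $\pi$ is a model, and $\cM$ is trivial by Lemma \ref{L:model}.
\end{proof}

\begin{thebibliography}{EMMW}

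\bibitem[A1]{A1} P.~Apisa, \emph{$GL_2\bR$ orbit closures in hyperelliptic components of strata}, Duke Math. J. \textbf{167} (2018).

\bibitem[A2]{A2} P.~Apisa, \emph{$GL_2\bR$-invariant measures in marked strata: generic marked points, Earle--Kra for strata, and illumination}, Geom. Topol. \textbf{24} (2020).

\bibitem[AEM]{AEM} A.~Avila, A.~Eskin and M.~M\"oller, \emph{Symplectic and isometric $SL(2,\bR)$-invariant subbundles of the Hodge bundle}, J. Reine Angew. Math. \textbf{732} (2017).

\bibitem[AW1]{AW1} P.~Apisa and A.~Wright, \emph{Marked points on translation surfaces}, Geom. Topol. \textbf{25} (2021).

\bibitem[AW2]{AW2} P.~Apisa and A.~Wright, \emph{Generalizations of the Eierlegende-Wollmilchsau}, Camb. J. Math. \textbf{10} (2022).

\bibitem[AW3]{AW3} P.~Apisa and A.~Wright, \emph{High rank invariant subvarieties}, Ann. of Math. \textbf{198} (2023).

\bibitem[EFW]{EFW} A.~Eskin, S.~Filip and A.~Wright, \emph{The algebraic hull of the Kontsevich--Zorich cocycle}, Ann. of Math. \textbf{188} (2018).

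\bibitem[EM]{EM} A.~Eskin and M.~Mirzakhani, \emph{Invariant and stationary measures for the $SL(2,\bR)$ action on moduli space}, Publ. Math. IH\'ES \textbf{127} (2018).

\bibitem[EMM]{EMM} A.~Eskin, M.~Mirzakhani and A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $SL(2,\bR)$ action on moduli space}, Ann. of Math. \textbf{182} (2015).

\bibitem[EMMW]{EMMW} A.~Eskin, C.~McMullen, R.~Mukamel and A.~Wright, \emph{Billiards, quadrilaterals and moduli spaces}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem[HLM]{HLM} P.~Hubert, E.~Lanneau and M.~M\"oller, \emph{Completely periodic directions and orbit closures of many pseudo-Anosov Teichmueller discs in $\mathcal{Q}(1,1,1,1)$}, Math. Ann. \textbf{353} (2012).

\bibitem[KZ]{KZ} M.~Kontsevich and A.~Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. \textbf{153} (2003).

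\bibitem[MMW]{MMW} C.~McMullen, R.~Mukamel and A.~Wright, \emph{Cubic curves and totally geodesic subvarieties of moduli space}, Ann. of Math. \textbf{185} (2017).

\bibitem[MW1]{MW1} M.~Mirzakhani and A.~Wright, \emph{The boundary of an affine invariant submanifold}, Invent. Math. \textbf{209} (2017).

\bibitem[MW2]{MW2} M.~Mirzakhani and A.~Wright, \emph{Full-rank affine invariant submanifolds}, Duke Math. J. \textbf{167} (2018).

\bibitem[N]{N} D.-M.~Nguyen, \emph{Parallelogram decompositions and generic surfaces in $\cH^{hyp}(4)$}, Geom. Topol. \textbf{15} (2011).

\bibitem[W1]{W1} A.~Wright, \emph{The field of definition of affine invariant submanifolds of the moduli space of abelian differentials}, Geom. Topol. \textbf{18} (2014).

\bibitem[W2]{W2} A.~Wright, \emph{Cylinder deformations in orbit closures of translation surfaces}, Geom. Topol. \textbf{19} (2015).

\end{thebibliography}

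\end{document}
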